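\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,bbm,enumitem,hyperref}
\usepackage[a4paper,margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\R{\mathbb R}
\def\cN{\mathcal N}
\def\one{\mathbbm 1}
\def\e{\mathbf e}
\def\eps{\varepsilon}
\def\HS{\mathrm{HS}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\remark}{\medskip\noindent{\bf Remark.}\ \ }

\title{\bf Universality of the least singular value\\ down to the invertibility threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be an $N\times N$ matrix with independent Bernoulli entries of parameter $p\le 1/2$, and let $\lambda_1(A)$ be its least singular value. We prove that
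\[
\P\Big(\sqrt{N/(p(1-p))}\,\lambda_1(A)>r\Big)=\exp\big(-2Ne^{-Np}-r-r^2/2\big)+o(1),
\]
uniformly in $p$ and $r\ge0$. Thus $\lambda_1(A)$ has the same limit law as in the Gaussian case exactly when $Np-\log N\to\infty$. Universality was previously known for $Np\ge N^{\eps}$. The result follows from a comparison theorem for the joint law of the smallest singular values, which allows unequal variances and a nonzero mean, and uses no moments beyond the second. In particular, the Gaussian limit law holds for every i.i.d.\ matrix with finite nonzero variance.
\end{abstract}

\tableofcontents

\section{Introduction}

For a real $m\times n$ matrix $X$ with $m\le n$, let $\lambda_1(X)\le\dots\le\lambda_m(X)$ be the square roots of the eigenvalues of $XX^\top$. Edelman \cite{Ed} showed that an $N\times N$ matrix $G$ with independent centered Gaussian entries of variance $1/N$ satisfies
\begin{equation}\label{edelman}
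\lim_{N\to\infty}\P\big(N\lambda_1(G)>r\big)=e^{-r-r^2/2},\qquad r\ge0 .
\end{equation}
Tao and Vu \cite{TV} proved the same for centered i.i.d.\ entries with a sufficiently high finite moment ($10^4$ moments suffice). Under a second moment assumption alone, the order of magnitude of $\lambda_1$ was found in \cite{RT,Ta}. Entries in the domain of attraction of a stable law are treated in \cite{Lo}. For dense matrices, much sharper information is now available as $r\to0$; see \cite{SSS,HC,Go}.

The sparse problem was taken up by Che and Lopatto \cite{CL}. Using Dyson Brownian motion, they proved \eqref{edelman} for a class of matrices that includes the Bernoulli$(p)$ matrix with $Np\ge N^\eps$. They suggested that a power of $\log N$ should suffice, and that even this is probably not the true threshold. To our knowledge their range has not been extended.

Invertibility is understood in a much larger range. Basak and Rudelson \cite{BR} proved that the Bernoulli matrix becomes invertible at $Np=\log N$, when its last zero row or column disappears. The singularity probability above this point is determined in \cite{LT,Hu}. The lower bound on $\lambda_1$ in \cite{BR} falls short of the expected order by a factor $\exp(-C\log(1/p)/\log(Np))$, which near the threshold is smaller than any negative power of $\log N$. For the related problem of bulk universality in undirected Erd\H{o}s--R\'enyi graphs, Henheik and Knowles \cite{HK} recently reached $Np\ge(\log N)^{2+\eps}$, building on \cite{BH}. For random regular graphs, see \cite{BH,HHW,OAI}.

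This paper determines the limit law of $\lambda_1$ for all $p\le1/2$. Zero rows and columns turn out to be the only obstruction to \eqref{edelman}, even inside the critical window $Np=\log N+O(1)$. The same argument extends the main theorem of \cite{CL} to logarithmic sparsity and reduces the moment assumption of \cite{TV} to finite variance.

We follow the strategy of Tao and Vu \cite{TV}: sample a few columns of the inverse, express them through the projections of a few rows onto the kernel of the other rows, and apply the central limit theorem. When $Np\approx\log N$, this requires almost all of the mass of a unit kernel vector to lie on coordinates of size $o(\sqrt{\log N/N})$. That is smaller than the largest coordinate of a uniform random unit vector, so supremum norm bounds such as those in \cite{HKM,HK} cannot supply it. Our main estimate is an $\ell^4$ bound with no logarithmic loss, which holds down to the invertibility threshold.

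Several devices in its proof are borrowed. We linearize a quadratic form with a Gaussian vector, as is done for heavy-tailed matrices in \cite{BG}, and then use Herbst's argument \cite{BLM}. We descend through spectral scales using monotonicity of the Green function, as in \cite{CMS,BKY}. Unequal variances are handled by a separate volume argument, inspired by the entropy method of Backhausz and Szegedy \cite{BS}.

\section{Overview and main results}\label{sec:main}

The proof has three steps. Step 1 shows that kernel vectors are delocalized; it occupies Sections \ref{sec:laplace} and \ref{sec:deloc}. Step 2, in Section \ref{sec:que}, shows that they are equidistributed with respect to the variance profile. Step 3, in Section \ref{sec:reduction}, reduces the problem to a small Gaussian matrix. Appendix \ref{app} contains two facts about zero rows and columns. In this section we state the results and deduce them from these steps.

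\begin{thm}\label{thm:bern}
Let $A$ be an $N\times N$ matrix with independent Bernoulli$(p)$ entries, and put $M=A/\sqrt{Np(1-p)}$.
\begin{enumerate}[label=(\roman*)]
\item There are absolute constants $C,c>0$ such that, for all $N\ge2$, $0<p\le1/2$ and $r\ge0$,
\[
\Big|\P\big(N\lambda_1(M)>r\big)-\exp\big(-2Ne^{-Np}-r-r^2/2\big)\Big|\le C(Np+\log N)^{-c}.
\]
\item For a sequence $p=p_N\in(0,1)$, the limit \eqref{edelman} holds for $M$ if and only if $Np(1-p)-\log N\to\infty$.
\end{enumerate}
\end{thm}

We now describe the general model. A \emph{line} of a matrix is a row or a column. We index lines by $x$ and write $M_x$ for the corresponding vector. The all-ones vector is $\e$, and $M^{(S)}$ denotes $M$ with the rows in $S$ deleted.

\begin{defn}\label{def:adm}
Let $0<\kappa\le1/4$ and $\log N\le D\le N^{1/20}$. Consider a real $N\times N$ matrix $M=B+(f/N)\e\e^\top$, where $|f|\le N$ is deterministic and the entries $b_{ij}$ of $B$ are independent and centered. Suppose that their variances $s_{ij}$ form a doubly stochastic matrix, with $\kappa/N\le s_{ij}\le 1/(\kappa N)$. With $b_{ij}'$ an independent copy of $b_{ij}$, set
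\[
\psi_{ij}(t)=\tfrac12\,\E\big[1-e^{-t(b_{ij}-b'_{ij})^2}\big],
\]
and let $\psi_x$ be the sum of the $\psi_{ij}$ along the line $x$. We call $M$ \emph{$(\kappa,D)$-admissible} if
\begin{equation}\label{adm}
\min_{i,j}\psi_{ij}(D)\ge\frac{\kappa D}{N},\qquad z:=\sum_x e^{-\psi_x(D^2)}\le D .
\end{equation}
Its \emph{error parameter} is $\delta=\beta+D^{-1}+\zeta$, where
\[
\beta=N\max_{i,j}\E\big[b_{ij}^2\min(1,|b_{ij}|)\big],\qquad \zeta=z-\sum_x\P(M_x=0).
\]
\end{defn}

\remark The condition $\beta\to0$ is a uniform Lindeberg condition. Roughly, $\psi_x(t)$ counts the entries of $M_x$ that fluctuate by at least $t^{-1/2}$. The function $\psi_{ij}$ is increasing and concave, and for all $t\ge 0$,
\begin{equation}\label{psi}
\frac{\kappa\min(t,D)}{N}\le\psi_{ij}(t)\le ts_{ij},\qquad \P(M_{ij}=0)\le e^{-\psi_{ij}(t)}.
\end{equation}
For the last bound, note that $a=\P(M_{ij}=0)$ satisfies $2\psi_{ij}\le1-a^2$ and $a\le e^{-(1-a^2)/2}$. It follows that $0\le\zeta\le z$, and that $M$ has a zero line with probability at most $z$.

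\medskip

Fix integers $k\ge1$ and $\nu\ge0$. We write $\widehat M=M^{(\{1,\dots,\nu\})}$, and let $\cN$ be the event that $\widehat M$ has no zero line. We record the $k$ smallest singular values of a matrix $X$ by
\[
\Lambda(X)=\Big(\frac1{1+\lambda_1(X)},\dots,\frac1{1+\lambda_k(X)}\Big)\in[0,1]^k .
\]
This choice is convenient because $1/(1+y)$ is $1$-Lipschitz both in $y$ and in $1/y$. Let $\mu_{k,\nu}$ be the limit law of $\Lambda(N\widehat G)$, for $G$ as in \eqref{edelman}. The existence of this limit is classical, and also follows from our proof. A \emph{test function} is a $1$-Lipschitz map $\Phi\colon[0,1]^k\to[0,1]$.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ such that every $(\kappa,D)$-admissible matrix $M$ and every test function $\Phi$ satisfy
\begin{equation}\label{main}
\Big|\E\big[\one_{\cN}\,\Phi(\Lambda(N\widehat M))\big]-\P(\cN)\int\Phi\,d\mu_{k,\nu}\Big|\le C\delta^c,
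\end{equation}
where $C$ depends only on $\kappa,k,\nu$. In particular, for $\nu=0$,
\begin{equation}\label{kolm}
\sup_{r\ge0}\Big|\P\big(N\lambda_1(M)>r\big)-\P(\cN)\,e^{-r-r^2/2}\Big|\le C\delta^c .
\end{equation}
\end{thm}

The first corollary contains the main theorem of \cite{CL}, which assumes $q\ge N^\alpha$ and bounds on higher moments. By Theorem \ref{thm:bern}, the order $\sqrt{\log N}$ cannot be lowered.

\begin{cor}\label{cor:q}
Let $M=B+(f/N)\e\e^\top$ have mean and variances as in Definition \ref{def:adm}, and suppose $\E|b_{ij}|^3\le C_1/(Nq)$. There are $C_2,C$ depending only on $\kappa, C_1$, and an absolute $c>0$, such that $q\ge C_2\sqrt{\log N}$ implies
\[
\sup_{r\ge0}\big|\P(N\lambda_1(M)>r)-e^{-r-r^2/2}\big|\le Cq^{-c}.
\]
\end{cor}

The second corollary with $p=1$ is the limit theorem of \cite{TV} for real entries, assuming only finite variance.

\begin{cor}\label{cor:iid}
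Fix a nonconstant real random variable $\xi$ with $\E\xi^2<\infty$. Let $A$ have i.i.d.\ entries distributed as $\chi\xi$, where $\chi$ is Bernoulli$(p)$ and independent of $\xi$, and $p=p_N\in(0,1]$. If $\liminf Np\,\P(\xi\ne0)/\log N>1$, then \eqref{edelman} holds for $M=A/\sqrt{N\Var(\chi\xi)}$.
\end{cor}

The third describes the nonzero singular values in the critical window.

\begin{cor}\label{cor:window}
In Theorem \ref{thm:bern}, suppose $Np=\log N+a+o(1)$, and let $\lambda_1^+\le\lambda_2^+\le\cdots$ be the nonzero singular values of $M$. Then $\big((1+N\lambda_l^+)^{-1}\big)_{l\le k}$ converges in law to $\sum_{\nu\ge0}\P(|U_1-U_2|=\nu)\,\mu_{k,\nu}$, where $U_1,U_2$ are independent Poisson variables of mean $e^{-a}$.
\end{cor}

\remark We do not claim that the exponent $c$ is optimal. We also do not treat complex or correlated entries, which are considered in \cite{CL}.

\medskip

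Below, $C,c>0$ denote constants that may change from line to line and depend only on $\kappa,k,\nu$, and $C_0$ is a sufficiently large constant of this kind. Besides \eqref{edelman}, we use one fact about Gaussian matrices \cite{Ed,SST}. If $W$ is $m\times m'$ with independent standard Gaussian entries and $m\le m'$, then
\begin{equation}\label{gsmall}
\P\big(\sqrt m\,\lambda_1(W)\le t\big)\le Ct .
\end{equation}
(The references treat $m=m'$, and adding columns only increases $\lambda_1$.)

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:setup}

We may assume that $\delta$ is small. Let $K$ be an integer with $C_0\le K\le\delta^{-1/500}$, and put
\[
n=K^8,\qquad n'=n+\nu .
\]
Choose a uniformly random set $I$ of $n$ rows of $\widehat M$, independently of $M$, and let $S=\{1,\dots,\nu\}\cup I$. The kernel of $M^{(S)}$ has dimension at least $n'$. Choose an $N\times n'$ matrix $V$ with orthonormal columns in this kernel, as a measurable function of $I$ and $M^{(S)}$. With $M_I$ the submatrix formed by the rows in $I$, define the $n\times n'$ matrix
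\[
Z=\sqrt N\,M_IV .
\]
Finally, let $W_n$ be an $(n-1)\times(n'-1)$ matrix with independent standard Gaussian entries.

Lemma \ref{lem:sample} shows that, on $\cN$, the vectors $\Lambda(N\widehat M)$ and $\Lambda(\sqrt nZ)$ are close. Lemma \ref{lem:clt} compares $Z$ with $W_n$. Together they give
\begin{equation}\label{key}
\Big|\E\big[\one_\cN\,\Phi(\Lambda(N\widehat M))\big]-\P(\cN)\,\E\Phi(\Lambda(\sqrt n\,W_n))\Big|\le CK^{-1/4}.
\end{equation}

The Gaussian matrix $G$ has $\psi_{ij}(t)\ge t/(2N)$ for $t\le N/10$. For large $N$ it is therefore $(1/4,N^{1/20})$-admissible, with error parameter tending to zero. So \eqref{key} applies to $G$ for each fixed $K\ge C_0$ and all large $N$. As $K$ is arbitrary, the laws of $\Lambda(N\widehat G)$ form a Cauchy sequence in the bounded Lipschitz metric. Their limit satisfies
\[
\Big|\int\Phi\,d\mu_{k,\nu}-\E\Phi(\Lambda(\sqrt n\,W_n))\Big|\le CK^{-1/4}.
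\]
Inserting this in \eqref{key} with $K=\lfloor\delta^{-1/500}\rfloor$ proves \eqref{main}.

For \eqref{kolm}, note that $\lambda_1(M)=0$ outside $\cN$, and that $\mu_{1,0}$ has a bounded density by \eqref{edelman}. Approximate the indicator of $[0,(1+r)^{-1})$ from above and below by functions with Lipschitz constant $\delta^{-c/2}$. This gives \eqref{kolm} with $c/2$ in place of $c$. \qed

\subsection{Proofs of Theorem \ref{thm:bern} and the corollaries}

\begin{proof}[Proof of Theorem \ref{thm:bern}]
We may take $N$ large. Put $d=Np(1-p)$. Then
\[
s_{ij}=1/N,\qquad \beta\le d^{-1/2},\qquad \psi_x(t)=N\psi_{ij}(t)=d(1-e^{-t/d}).
\]
Suppose $d\ge\frac12\log N$, and take $D=\max(\log N,\min(d,N^{1/20}))$. Then $|f|\le N$ and $D\le2d$, so the first condition in \eqref{adm} holds with $\kappa=1/4$. If $d\ge3\log N$, then $\psi_x(D^2)\ge2\log N$. If $d\le 3\log N$, then $e^{-D^2/d}\le N^{-1/3}$. Hence
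\begin{equation}\label{zbern}
z\le 2/N\quad(d\ge3\log N),\qquad z=2Ne^{-d}\big(1+O(N^{-1/4})\big)\quad(d\le3\log N).
\end{equation}

For (i), write $\ell=Ne^{-Np}$. If $d\ge3\log N$, then $\zeta$, $1-\P(\cN)$ and $\ell$ are all $O(1/N)$, and \eqref{kolm} gives the claim.

Next suppose $d\le3\log N$ and $\ell\le\frac13\log N$. Then $d\ge\frac12\log N$, and both $Ne^{-d}$ and $N(1-p)^N$ equal $\ell(1+O(N^{-1}\log^2N))$. By \eqref{zbern}, $z\le D$ and $\zeta=O(N^{-1/5})$. Lemma \ref{lem:harris} gives
\[
\P(\cN)=\big(1-(1-p)^N\big)^{2N}+O(N^{-1/2})=e^{-2\ell}+O(N^{-1/2}),
\]
and the claim again follows from \eqref{kolm}.

If $\ell>\frac13\log N$, then $\P(\lambda_1(M)>0)\le\exp(-N(1-p)^N)$. This bound is increasing in $p$, so it is $O(N^{-1/4})$. So is $e^{-2\ell}$, which completes the proof of (i).

For (ii), if $d-\log N\to\infty$, then $z\to0$ by \eqref{zbern}, and \eqref{kolm} applies. Otherwise, along a subsequence, $N\min(p,1-p)\le\log N+O(1)$. With probability bounded away from zero, $A$ then has two zero rows or two all-ones rows, and is singular.
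\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:q}]
We have $\beta\le C_1/q$, and $q\le C\sqrt N$ by Jensen's inequality. From $1-e^{-y^2}\ge y^2-|y|^3$ we get $\psi_{ij}(t)\ge\frac{\kappa}{2N}\min(t,c_0q^2)$, where $c_0=c_0(\kappa,C_1)>0$. Take $D=\max(\log N,\min(c_0q^2,N^{1/20}))$. If $C_2$ and $N$ are large, then $D\le c_0q^2$ and $\psi_x(D^2)\ge2\log N$. Thus $M$ is $(\kappa/2,D)$-admissible with $z\le2/N$ and $\delta\le Cq^{-1/10}$. Apply \eqref{kolm}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iid}]
Here constants depend on $\xi$. The variance $\sigma^2=\Var(\chi\xi)$ lies between $p\Var\xi$ and $p\,\E\xi^2$. Hence $f=O(\sqrt N)$ and
\[
\beta\le C\,\E\Big[(\xi^2+1)\min\Big(1,\frac{|\xi|+1}{\sqrt{Np}}\Big)\Big]\longrightarrow0 .
\]
With $\xi'$ an independent copy of $\xi$,
\[
N\psi_{ij}(t)=Np(1-p)\,\E\big[1-e^{-t\xi^2/(N\sigma^2)}\big]+\frac{Np^2}2\,\E\big[1-e^{-t(\xi-\xi')^2/(N\sigma^2)}\big]\ge c\min(t,Np).
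\]
Take $D=\log N$. The first condition in \eqref{adm} holds for some fixed $\kappa$. If $Np\ge C\log N$ with $C$ large, then $z\le2/N$. Otherwise $D^2/(N\sigma^2)\to\infty$, and at $t=D^2$ the first term above is $(1-o(1))Np\,\P(\xi\ne0)$. In both cases $z\to0$, and \eqref{kolm} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:window}]
By Lemma \ref{lem:harris}, the numbers of zero rows and of zero columns converge jointly in law to $(U_1,U_2)$. Condition on the sets of zero rows and columns, of fixed sizes $u_1,u_2$, and delete them. What remains is an $(N-u_1)\times(N-u_2)$ Bernoulli matrix conditioned to have no zero line. By Harris's inequality, the event conditioned on has probability bounded away from zero.

After transposing if necessary, apply \eqref{main} in dimension $N-\min(u_1,u_2)$ with $\nu=|u_1-u_2|$. The hypotheses were checked in the proof of Theorem \ref{thm:bern}. By \eqref{gsmall}, $\mu_{k,\nu}$ gives no mass to $\{y_1=1\}$, so the remaining matrix has full rank with probability tending to one. Its singular values are then the nonzero singular values of $M$.
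\end{proof}

\section{A Laplace transform estimate}\label{sec:laplace}

The following lemma says that the lower tail of a positive quadratic form is governed by the diagonal of its matrix. It matters in the critical window that the exponent is accurate to within a factor $1+O(t/K)$.

\begin{lem}\label{lem:laplace}
Let $Y$ be a random vector with independent coordinates of variance at most $1/(\kappa N)$ and arbitrary means. Put $\psi_j(t)=\frac12\E[1-\exp(-t\widetilde Y_j^2)]$, where $\widetilde Y_j=Y_j-Y_j'$ and $Y'$ is an independent copy of $Y$. If $\Gamma$ is deterministic and $0\le\Gamma\le N/K$, then for $t>0$,
\[
\E e^{-t\langle Y,\Gamma Y\rangle}\le\exp\Big(-\frac{\sum_j\psi_j(t\Gamma_{jj})}{1+2t/(\kappa K)}\Big).
\]
\end{lem}

\begin{proof}
Since $a\le e^{-(1-a^2)/2}$ for $a\in[0,1]$,
\begin{equation}\label{charf}
\big|\E e^{\mathrm iuY_j}\big|\le e^{-F_j(u)},\qquad F_j(u)=\tfrac12\E\big[1-\cos(u\widetilde Y_j)\big].
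\end{equation}
Let $\gamma$ be a standard Gaussian vector, $\xi=\sqrt{2t}\,\Gamma^{1/2}\gamma$, and $F=\sum_jF_j(\xi_j)$. Then
\[
\E e^{-t\langle Y,\Gamma Y\rangle}=\E e^{\mathrm i\langle\xi,Y\rangle}\le\E e^{-F},\qquad \E F=\sum_j\psi_j(t\Gamma_{jj}).
\]
By the Cauchy--Schwarz inequality and $\sin^2\le2(1-\cos)$, we have $(F_j')^2\le2F_j/(\kappa N)$. Therefore $|\nabla_\gamma F|^2\le2\alpha F$, where $\alpha=2t/(\kappa K)$.

The Gaussian logarithmic Sobolev inequality \cite{BLM} now gives, for $u>0$,
\[
\operatorname{Ent}(e^{-uF})\le\frac{u^2}2\E\big[|\nabla_\gamma F|^2e^{-uF}\big]\le\alpha u^2\,\E\big[Fe^{-uF}\big].
\]
In terms of $H(u)=-\log\E e^{-uF}$, this reads $H-uH'\le\alpha u^2H'$. Equivalently, $H(u)(1+\alpha u)/u$ is nondecreasing. Its limit at $u=0$ is $\E F$, so $H(1)\ge\E F/(1+\alpha)$.
\end{proof}

\section{Delocalization}\label{sec:deloc}

\subsection{Preliminaries}

Let $M$ be admissible. Throughout this section we fix $K_0$ with $C_0\le K_0\le D$ and a deterministic set $S$ with $|S|\le K_0$, and we write $X=M^{(S)}$. For $K_0\le K\le N$ and $\eta=K/N$, define
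\[
\Gamma(X)=\eta(\eta^2+X^\top X)^{-1}.
\]
Set $g_j=\Gamma(X)_{jj}$ for a column $j$, and $g_i=\Gamma(X^\top)_{ii}$ for a row $i$. We write $g_x(K)$ to show the dependence on $K$, and put $\tau(K)=N^{-1}\sum_xg_x(K)$, where the sum is over all lines of $X$.

\begin{prop}\label{prop:deloc}
With probability at least $1-C(K_0^{-1/2}+\zeta)$, either $X$ has a zero line or
\[
\frac1N\sum_xg_x(K_0)^2\le K_0^2 .
\]
\end{prop}

This controls kernel vectors. Indeed, if $P$ is the orthogonal projection onto $\ker X$, then $P\le\eta\Gamma(X)$, so
\begin{equation}\label{kernel}
NP_{jj}\le Kg_j(K).
\end{equation}
The same holds for $\ker X^\top$ and the rows.

We use some standard identities. By the spectral theorem, for $K\le K'$,
\begin{equation}\label{mono}
g_x(K)\le\frac NK,\qquad g_x(K)\le\frac{K'}Kg_x(K'),\qquad \frac1N\sum_{\text{columns}}g_j-\frac1N\sum_{\text{rows}}g_i=\frac{|S|}K\in[0,1].
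\end{equation}
By the Schur complement formula, for a row $i$,
\begin{equation}\label{schur}
g_i^{-1}=\eta+\big\langle X_i,\Gamma(X^{(i)})X_i\big\rangle .
\end{equation}
Deleting rows increases $\Gamma$, and deleting $r$ rows changes it by a matrix of rank at most $r$ and norm at most $1/\eta$. Thus, for a set $J$ of rows and $i\in J$,
\begin{equation}\label{minor}
\Gamma(X)\le\Gamma(X^{(i)})\le\Gamma(X^{(J)}),\qquad \tr\Gamma(X^{(J)})\le\tr\Gamma(X)+|J|/\eta .
\end{equation}
The analogues of \eqref{schur} and \eqref{minor} hold for columns. The proofs of the next two lemmas are symmetric in rows and columns, and we give them for rows.

\subsection{Estimates at one scale}

Let $\mathcal E$ be the event
\[
\|B^{(S)}\|_\HS^2+|B^{(S)}\e|^2+|(B^{(S)})^\top\e|^2\le N\sqrt{K_0}.
\]
The left side has mean at most $3N$, so $\P(\mathcal E^c)\le3K_0^{-1/2}$. We first show that an upper bound on $\tau$ forces a lower bound on most $g_x$.

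\begin{lem}\label{lem:lower}
There is $c_1\in(0,1)$ such that, for $L\ge1$ and $D^{-4}\le\eps\le1$,
\[
\P\Big(\mathcal E,\ \tau(K)\le L,\ \#\{x: g_x(K)<c_1\eps/L\}\ge\eps N\Big)\le2e^{-\sqrt K}.
\]
\end{lem}

\begin{proof}
Call a row $i$ bad if $g_i<c_1\eps/L$. We bound the probability that $\mathcal E$ holds, $\tau\le L$, and at least $\eps N/2$ rows are bad.

Let $r=\lceil\sqrt K\rceil$, so that $r\le\eps N/4$. Fix a set $J$ of $r$ rows. Write $X'=X^{(J)}$, $B'=B^{(S\cup J)}$ and $\Gamma'=\Gamma(X')$, and let $m'\ge N/2$ be the number of rows of $X'$. On $\mathcal E\cap\{\tau\le L\}$,
\begin{equation}\label{twobounds}
\tr\Gamma'\le3NL,\qquad |B'^\top\e|^2\le 2(1+r)N\sqrt{K_0}\le8NK .
\end{equation}
Both conditions depend only on $X'$. Condition on $X'$ and assume that they hold.

Every row has mean $a=(f/N)\e=(X'^\top\e-B'^\top\e)/m'$. Since $\|X'\Gamma'X'^\top\|\le\eta$ and $\|\Gamma'\|\le N/K$,
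\[
\langle a,\Gamma'a\rangle\le\frac2{m'^2}\big(\eta m'+8N^2\big)\le C .
\]
So for $i\in J$, the variable $\eta+\langle X_i,\Gamma'X_i\rangle$ has conditional mean at most $CL$. By \eqref{schur} and \eqref{minor}, it exceeds $L/(c_1\eps)$ when $i$ is bad. These $r$ variables are conditionally independent. By Markov's inequality, the probability that \eqref{twobounds} holds and all rows in $J$ are bad is at most $(Cc_1\eps)^r$.

If at least $\eps N/2$ rows are bad, a uniformly chosen $J$ consists of bad rows with probability at least $(\eps/4)^r$. Averaging over $J$ bounds the probability in question by $(4Cc_1)^r$, which is at most $e^{-r}$ for small $c_1$.
\end{proof}

Conversely, lower bounds along the columns give upper bounds along the rows. If the lines $x$ and $y$ cross, we write $\psi_{xy}$ for the function attached to their common entry.

\begin{lem}\label{lem:upper}
Fix a line $x$ of $X$ and $a,t,u>0$. Let $\mathcal A$ be the event that $\sum_y\psi_{xy}(ta)\one_{\{g_y\ge a\}}\ge u$, where $y$ ranges over the lines of $X$ crossing $x$. With $u'=u/(1+2t/(\kappa K))$,
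\[
\P(\mathcal A,\ g_x\ge t)\le e^{1-u'},\qquad \P(\mathcal A,\ g_x\ge t,\ X_x\ne0)\le e\,\big(e^{-u'}-\P(X_x=0)\big)_+ .
\]
\end{lem}

\begin{proof}
Let $x=i$ be a row, $\Gamma'=\Gamma(X^{(i)})$ and $Q=\langle X_i,\Gamma'X_i\rangle$. By \eqref{minor}, $\mathcal A$ implies $\sum_j\psi_{ij}(t\Gamma'_{jj})\ge u$, and this last event is independent of $X_i$. By \eqref{schur}, $g_i\ge t$ implies $tQ\le1$. Hence
\[
\one_{\{g_i\ge t\}}\le e\cdot e^{-tQ},\qquad \one_{\{g_i\ge t,\,X_i\ne0\}}\le e\,\big(e^{-tQ}-\one_{\{X_i=0\}}\big).
\]
Condition on $X^{(i)}$ and apply Lemma \ref{lem:laplace}.
\end{proof}

\subsection{Bootstrap}

A \emph{scale} is a number $K\le N$ in the sequence $K_0,2K_0,4K_0,\dots$. Let $K_1$ be the smallest scale that is at least $D^{11}$. Define
\[
L=L(K)=\min(K,D)^{1/2},\qquad \mathcal X(K)=\{x:g_x(K)>L(K)^2\}.
\]

\begin{lem}\label{lem:events}
With probability at least $1-C(K_0^{-1/2}+\zeta)$, the following hold at all scales $K$.
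\begin{enumerate}[label=(\alph*)]
\item If $\tau(K)\le L$, then $|\mathcal X(K)|\le e^{-cL}N$.
\item The inequality $g_x(K)\ge L/20$ holds for fewer than $N/(20L)$ rows, or for fewer than $N/(20L)$ columns.
\item If $K\ge K_1$ and $\tau(K)\le L$, then at most $K$ lines have $g_x(K)\ge D^7$.
\item If $K=K_1$ and $\tau(K)\le L$, then every line with $g_x(K)\ge D^7$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
We discard $\mathcal E^c$ and, at each scale, the events in Lemma \ref{lem:lower} for $\eps=1/4$ and $\eps=D^{-4}$.

(a) If $\tau\le L$, every line is crossed by at least $N/2$ lines with $g_y\ge a:=c_1/(4L)$. Take $t=L^2\le K$. By \eqref{psi}, the event $\mathcal A$ of Lemma \ref{lem:upper} holds for every $x$ with $u=cL$. So the expectation of $|\mathcal X(K)|$ on this event is at most $2Ne^{1-cL}$. By Markov's inequality, after decreasing $c$, statement (a) fails with probability at most $Ce^{-cL}$.

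(b) Take $a=t=L/20$. If at least $N/(20L)$ columns have $g_j\ge a$, then $\mathcal A$ holds for every row with $u=\kappa L/8000$. On this event, the expected number of rows with $g_i\ge L/20$ is at most $Ne^{1-cL}$. So (b) fails with probability at most $20Le^{1-cL}$.

(c), (d) Now $L=\sqrt D$. If $\tau\le L$, all but $D^{-4}N$ lines have $g_y\ge a:=D^{-5}$. Take $t=D^7$, so that $ta=D^2$. By the upper bound in \eqref{psi}, $\mathcal A$ holds for every $x$ with
\[
u=\psi_x(D^2)-(D^{-4}N+|S|)\frac{D^2}{\kappa N}\ge\psi_x(D^2)-CD^{-2}.
\]
Since $\psi_x(D^2)\le D^2$ and $t/K\le D^{-4}$, we also have $u'\ge\psi_x(D^2)-CD^{-2}$. On this event, the expected number of lines with $g_x\ge D^7$ is thus at most $Cz\le CD$. So (c) fails with probability at most $CD/K$. As $\P(X_x=0)\ge\P(M_x=0)$, the expected number of nonzero such lines is at most
\[
e\sum_x\Big((1+CD^{-2})e^{-\psi_x(D^2)}-\P(M_x=0)\Big)\le C(\zeta+D^{-1}).
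\]
This bounds the probability that (d) fails.

It remains to sum over scales. We have $\sum_{K\ge K_1}D/K\le 2D^{-10}$. There are at most $2\log N\le2D$ scales, so $\sum_Ke^{-cL(K)}\le Ce^{-c\sqrt{K_0}}+2De^{-c\sqrt D}\le CK_0^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:deloc}]
Assume (a)--(d), and that $X$ has no zero line. The rest of the argument is deterministic. We show by downward induction on the scale that $\tau(K)\le L(K)/4$. At the largest scale, $\tau\le4$ by \eqref{mono}, and the claim holds because $L\ge\sqrt{C_0}$.

Suppose it holds at all scales larger than $K$. By \eqref{mono}, $\tau(K)\le2\tau(2K)\le L(K)$. So the hypothesis $\tau\le L$ in (a), (c) and (d) is satisfied at all scales $K'\ge K$. We claim that
\begin{equation}\label{tail}
\frac1N\sum_{x\in\mathcal X(K)}g_x(K)\le2 .
\end{equation}

If $K\ge K_1$, then (a), (c) and $g_x\le N/K$ bound the left side by $1+D^7e^{-c\sqrt D}\le2$.

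If $K<K_1$ and $x\in\mathcal X(K)$, let $K'$ be the largest scale in $[K,K_1]$ with $x\in\mathcal X(K')$. When $K'<K_1$, we have $g_x(2K')\le L(2K')^2\le2K'$. When $K'=K_1$, we have $g_x(K')\le D^7\le K'$ by (d). In both cases \eqref{mono} gives $g_x(K)\le4K'^2$. Also $L(K')\ge(K'/2)^{1/22}$, because $K'\le2D^{11}$. By (a),
\begin{equation}\label{tail2}
\frac1N\sum_{x\in\mathcal X(K)}g_x(K)^2\le\sum_{K'\ge K_0}16K'^4\exp\big(-cK'^{1/22}\big)\le1,
\end{equation}
if $C_0$ is large. This implies \eqref{tail}, since $g_x>1$ on $\mathcal X(K)$.

Now consider the side, rows or columns, singled out in (b). Split its lines according to whether $g_x<L/20$, $L/20\le g_x\le L^2$, or $g_x>L^2$. Its contribution to $\tau(K)$ is at most $L/20+L/20+2$. By \eqref{mono}, the contribution of the other side exceeds this by at most $1$. Hence $\tau(K)\le L/5+5\le L/4$, which closes the induction.

At $K=K_0$, \eqref{tail2} gives $N^{-1}\sum_xg_x^2\le L^2\tau+1\le K_0^{3/2}/4+1\le K_0^2$.
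\end{proof}

\section{Equidistribution of kernel vectors}\label{sec:que}

For $v\in\R^N$, put $\sigma_i(v)^2=\sum_js_{ij}v_j^2$. This is the variance of $\langle M_i,v\rangle$ when $v$ is deterministic. The next proposition is trivial when all $s_{ij}$ equal $1/N$, so this section is needed only for unequal variances.

\begin{prop}\label{prop:que}
Let $M$ be admissible, $C_0\le K\le\delta^{-1/50}$, and let $S$ be deterministic with $|S|\le K$. With probability at least $1-CN^{-1/2}$, every $v\in\ker M^{(S)}$ with
\begin{equation}\label{flat}
|v|^2=N,\qquad \sum_jv_j^4\le K^4N
\end{equation}
satisfies $\max_{1\le i\le N}|\sigma_i(v)^2-1|\le K^{-2}$.
\end{prop}

Write $X=M^{(S)}$ and set
\[
\eps=K^{-2},\qquad\rho=K^{-5},\qquad\omega=\rho^2/2 .
\]
The hypothesis gives $\beta\le K^{-50}$ and $N\ge K^{1000}$. Fix a row $i_0$ and a sign, and put $d_j=\pm(Ns_{i_0j}-1)$. Then $\sum_jd_j=0$ and $|d_j|\le1/\kappa$. Let $\mathcal V$ be the set of vectors satisfying \eqref{flat} and $\sum_jd_jv_j^2\ge\eps N$. We must show that $\ker X$ avoids $\mathcal V$. Let $\mathcal B$ be the set of points within distance $\rho\sqrt N$ of $\mathcal V$, and define
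\[
\mathcal Z=\int_{\mathcal B}\exp\Big(-\frac{|Xy|^2}{2\omega^2}\Big)\,dy .
\]
We will see that a kernel vector in $\mathcal V$ makes $\mathcal Z$ exponentially larger than its mean.

\subsection{The determinant}

\begin{lem}\label{lem:det}
With probability at least $1-CN^{-1/2}$, we have $\log\det(\rho^2+X^\top X)\le-N+4\rho N$.
\end{lem}

\begin{proof}
We first treat the square matrix $B$. Define $\Gamma(B)$ and $g_x$ as in Section \ref{sec:deloc}, now for any $\eta>0$, and let $t(\eta)=N^{-1}\E\tr\Gamma(B)$. By \eqref{schur}, \eqref{minor} and Jensen's inequality, each row satisfies
\[
\E g_i\ge\Big(\eta'+\sum_js_{ij}\E g_j\Big)^{-1},\qquad\eta'=\eta+\frac1{\kappa N\eta}.
\]
Averaging over $i$, with Jensen's inequality and double stochasticity, gives $t\ge1/(\eta'+t)$. Let $\varrho$ be the semicircle law on $[-2,2]$, and
\[
\mathsf m(\eta)=\int\frac{\eta}{\eta^2+y^2}\,d\varrho(y)=\frac{\sqrt{\eta^2+4}-\eta}2 .
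\]
We obtain $t(\eta)\ge\mathsf m(\eta')\ge\mathsf m(\eta)-C/(N\eta(1+\eta^2))$.

Put $F=\log\det(\rho^2+B^\top B)$. The identity
\[
\log(\rho^2+y^2)=2\log\rho+2\int_\rho^\infty\Big(\frac1\eta-\frac{\eta}{\eta^2+y^2}\Big)\,d\eta
\]
then gives
\[
\frac{\E F}N\le\int\log(\rho^2+y^2)\,d\varrho(y)+\frac C{N\rho}\le-1+2\rho+\frac C{N\rho},
\]
where we used $\int\log y^2\,d\varrho=-1$ and $\mathsf m\le1$. Deleting row $i$ changes $F$ by at most $\log(1+|B_i|^2/\rho^2)\le|B_i|/\rho$. By the Efron--Stein inequality, $\Var F\le N/\rho^2$. So $F\le\E F+\rho N$ with probability at least $1-N^{-1/2}$.

Finally, $X^\top X\le M^\top M$, and $M-B$ has rank at most one. By interlacing,
\[
\det(\rho^2+X^\top X)\le(1+\|M\|^2/\rho^2)\,e^F .
\]
Since $\|M\|\le N+\|B\|_\HS\le2N$ with probability at least $1-1/N$, the lemma follows.
\end{proof}

\subsection{The first moment}

\begin{lem}\label{lem:first}
We have $\E\mathcal Z\le(2\pi e\omega^2)^{N/2}e^{-c\eps^2N}$.
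\end{lem}

\begin{proof}
Fix $y\in\mathcal B$ and $v\in\mathcal V$ with $|y-v|^2\le\rho^2N$. Then $\sum_j|y_j^2-v_j^2|\le3\rho N$, and $c\le\sigma_i(y)\le C$ for all $i$. We begin by proving that
\begin{equation}\label{onerow}
\E\exp\Big(-\frac{\langle M_i,y\rangle^2}{2\omega^2}\Big)\le\frac{\omega e^{C\rho}}{\sigma_i(y)} .
\end{equation}

Let $H=K^2/\rho$. From $y_j^2\one_{\{|y_j|>H\}}\le4v_j^2\one_{\{|v_j|>H/2\}}+4(y_j-v_j)^2$ and \eqref{flat}, the coordinates with $|y_j|>H$ contribute at most $C\rho^2$ to $\sigma_i(y)^2$. The inequality $1-\cos a\ge a^2/2-a^2\min(1,|a|)$ and \eqref{charf} give, for $|u|\le H/\omega^2$,
\[
\big|\E e^{\mathrm iuM_{ij}}\big|\le\exp\Big(-\frac{u^2s_{ij}}2\big(1-C\beta H\omega^{-2}\big)\Big)\le\exp\Big(-\frac{u^2s_{ij}}2(1-\rho)\Big).
\]
The left side of \eqref{onerow} equals $\E\exp(\mathrm i\gamma\langle M_i,y\rangle/\omega)$, where $\gamma$ is an independent standard Gaussian variable. For $|\gamma|\le1/\omega$, apply the last bound to the coordinates with $|y_j|\le H$, and bound the other factors by $1$. The result is at most
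\[
\E\exp\Big(-\frac{\gamma^2\sigma_i(y)^2(1-C\rho)}{2\omega^2}\Big)+\P(|\gamma|>1/\omega)\le\frac{\omega}{\sigma_i(y)\sqrt{1-C\rho}}+\omega^2 .
\]
This proves \eqref{onerow}. The missing rows cost a factor $(C/\omega)^{|S|}\le e^{\rho N}$, so
\begin{equation}\label{EZ}
\E\mathcal Z\le\omega^Ne^{C\rho N}\int_{\mathcal B}\prod_{i=1}^N\sigma_i(y)^{-1}\,dy .
\end{equation}

Next we discretize the variances, using Maurey's empirical method. The vector $(\sigma_i(v)^2)_i$ is a convex combination of the $N$ vectors $(Ns_{ij})_i$, with weights $v_j^2/N$. Sampling $r=\lceil\rho^{-2}\rceil$ of them independently according to these weights shows that some average $h$ of $r$ of them has $\sum_i(\sigma_i(v)^2-h_i)^2\le C\rho^2N$. Thus $\mathcal B$ is covered by at most $N^r\le e^{\rho N}$ sets
\[
\mathcal B_h=\Big\{y\in\mathcal B:\sum_i|\sigma_i(y)^2-h_i|\le C\rho N\Big\},
\]
where $\kappa\le h_i\le1/\kappa$ and $\sum_ih_i=N$.

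Fix $h$. Put $\theta_j=\sum_is_{ij}/h_i\in[\kappa,1/\kappa]$, and let $0<\alpha\le\kappa^2/2$. On $\mathcal B_h$,
\[
\prod_i\sigma_i(y)^{-1}\le e^{C\rho N}\prod_ih_i^{-1/2},\qquad\sum_j(\theta_j-\alpha d_j)y_j^2\le N(1-\alpha\eps+C\rho).
\]
The second bound uses $\sum_j\theta_jy_j^2=\sum_i\sigma_i(y)^2/h_i$. It allows us to bound the volume of $\mathcal B_h$ by a Gaussian integral, which gives
\begin{equation}\label{vol}
\int_{\mathcal B_h}\prod_i\sigma_i(y)^{-1}\,dy\le(2\pi e)^{N/2}e^{C\rho N-T/2},\qquad T=\alpha\eps N+\sum_i\log h_i+\sum_j\log(\theta_j-\alpha d_j).
\end{equation}

Let $\Delta^2=N^{-1}\sum_i(h_i-1)^2$. The logarithm is strongly concave on $[\kappa,1/\kappa]$, so for each $j$,
\[
\log\theta_j+\sum_is_{ij}\log h_i\ge c\sum_is_{ij}(h_i^{-1}-\theta_j)^2\ge\frac cN\sum_i(h_i-\theta_j^{-1})^2\ge c\Delta^2 .
\]
Summing over $j$ yields $\sum_j\log\theta_j+\sum_i\log h_i\ge c\Delta^2N$. Jensen's inequality also gives $\sum_j(\theta_j-1)^2\le C\Delta^2N$. Since $\sum_jd_j=0$, it follows that $|\sum_jd_j/\theta_j|\le C\Delta N$. Therefore
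\[
T/N\ge\alpha\eps+c\Delta^2-C\alpha\Delta-C\alpha^2\ge\alpha\eps-C\alpha^2 .
\]
Taking $\alpha$ to be a small multiple of $\eps$ gives $T\ge c\eps^2N$. As $\rho=\eps^2/K$, the lemma follows from \eqref{EZ} and \eqref{vol}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:que}]
Suppose that the bound in Lemma \ref{lem:det} holds and that $v\in\mathcal V\cap\ker X$. A centered Gaussian vector with covariance $\omega^2(\rho^2+X^\top X)^{-1}$ has mean square norm at most $\rho^2N/4$. It therefore has norm at most $\rho\sqrt N$ with probability at least $3/4$. Translating by $v$, we get
\[
\mathcal Z\ge\int_{|y|\le\rho\sqrt N}\exp\Big(-\frac{|Xy|^2+\rho^2|y|^2}{2\omega^2}\Big)dy\ge\frac34\cdot\frac{(2\pi\omega^2)^{N/2}}{\det(\rho^2+X^\top X)^{1/2}}\ge\frac34(2\pi e\omega^2)^{N/2}e^{-2\rho N}.
\]
By Lemma \ref{lem:first} and Markov's inequality, this has probability at most $e^{-c\eps^2N}$. Take a union bound over the $2N$ choices of $i_0$ and the sign. The event of Lemma \ref{lem:det} does not depend on these choices.
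\end{proof}

\section{Reduction to a small Gaussian matrix}\label{sec:reduction}

We return to the notation of Section \ref{sec:setup}. Note that $n'\le\delta^{-1/50}\le D$.

We will twice use the following form of the Schur complement formula, which is the projection lemma of \cite{TV}. Let $Y$ have linearly independent rows, and let $c_i$ be the columns of $Y^\top(YY^\top)^{-1}$. The nonzero singular values of this matrix are the reciprocals of those of $Y$. If $J$ is a set of rows and $P$ is the orthogonal projection onto $\ker Y^{(J)}$, then
\begin{equation}\label{proj}
\big(\langle c_i,c_{i'}\rangle\big)_{i,i'\in J}=(Y_JPY_J^\top)^{-1}.
\end{equation}

\subsection{Central limit theorem}

\begin{lem}\label{lem:clt}
For every test function $\Phi$,
\[
\Big|\E\big[\one_\cN\,\Phi(\Lambda(\sqrt nZ))\big]-\P(\cN)\,\E\Phi(\Lambda(\sqrt n\,W_n))\Big|\le Cn^{-1/4}.
\]
\end{lem}

\begin{proof}
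Condition on $I$. By Lemma \ref{lem:zero}, at a cost of $C\delta$ we may replace $\cN$ by the event that $M^{(S)}$ has no zero line. Apply Propositions \ref{prop:deloc} and \ref{prop:que} with $n'$ in place of $K_0$ and $K$. After discarding an event of probability $Cn^{-1/2}$, we condition on a matrix $M^{(S)}$ with no zero line that satisfies both conclusions.

Let $u_j\in\R^{n'}$ be the $j$th row of $\sqrt NV$. By \eqref{kernel}, $\sum_j|u_j|^4\le n'^4N$. So for each unit vector $a$, the kernel vector $\sqrt NVa$ satisfies \eqref{flat}. Hence the matrices $\Sigma_i=\sum_js_{ij}u_ju_j^\top$ obey
\begin{equation}\label{cov}
\|\Sigma_i-\mathrm{Id}\|\le n^{-2}.
\end{equation}
The rows of $Z$ are $\theta+\sum_jb_{ij}u_j$ for $i\in I$, where $\theta=(f/N)\sum_ju_j$ is now deterministic.

The function $F(Z)=\Phi(\Lambda(\sqrt nZ))$ takes values in $[0,1]$ and is $\sqrt n$-Lipschitz in the Hilbert--Schmidt norm. Convolve it with a Gaussian density of standard deviation $n^{-2}$ in each entry. This changes it by at most $Cn^{-1/2}$, and the second and third derivatives of the result in any unit direction are at most $Cn^6$.

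Following Lindeberg, replace the $b_{ij}$, $i\in I$, one at a time by centered Gaussian variables with the same variances. We use Taylor's theorem and
\[
\min(b^2|u|^2,|b|^3|u|^3)\le b^2\min(1,|b|)\,(|u|^2+|u|^3).
\]
The total error is at most
\[
Cn^6\cdot n\cdot\frac{\beta+N^{-1/2}}N\sum_j\big(|u_j|^2+|u_j|^3\big)\le Cn^{10}\delta\le Cn^{-1/2}.
\]
Row $i$ is now Gaussian with covariance $\Sigma_i$. By \eqref{cov}, replacing each $\Sigma_i$ by the identity costs a further $Cn^{-1/2}$. We are left with $Y=W+\e\theta^\top$, where $W$ is a standard $n\times n'$ Gaussian matrix.

It remains to remove the mean. Multiplying on the left by an orthogonal matrix, we may assume that only the first row $Y_1$ has nonzero mean. Define $c_1,\dots,c_n$ as in \eqref{proj}. Then $1/|c_1|$ is the distance from $Y_1$ to the span of the other rows, so $\P(|c_1|>n^{1/4})\le n^{-1/4}$, whatever the mean.

By \eqref{proj}, the singular values of $(c_2,\dots,c_n)$ are the reciprocals of those of the matrix formed by $Y_2,\dots,Y_n$ projected onto $Y_1^\perp$. In an orthonormal basis of $Y_1^\perp$, that matrix is distributed as $W_n$. Under this coupling, Weyl's inequality gives $|\lambda_l(Y)^{-1}-\lambda_l(W_n)^{-1}|\le|c_1|$ for $l\le k$. So $|\Lambda(\sqrt nY)-\Lambda(\sqrt n\,W_n)|\le Cn^{-1/4}$ with probability at least $1-n^{-1/4}$.
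\end{proof}

\subsection{Sampling}

\begin{lem}\label{lem:sample}
We have
\[
\P\Big(\cN,\ \big|\Lambda(N\widehat M)-\Lambda(\sqrt nZ)\big|>CK^{-1/4}\Big)\le CK^{-1/4}.
\]
\end{lem}

\begin{proof}
Let $t=K^{-1/4}$, and apply Lemma \ref{lem:clt} to $\Phi(y)=(y_1-1+2t)_+$. By \eqref{gsmall}, the Gaussian expectation is at most $Ct^2$. Since $\Phi(\Lambda(\sqrt nZ))\ge t$ when $\sqrt n\lambda_1(Z)\le t$, we obtain
\begin{equation}\label{Zsmall}
\P\big(\cN,\ \sqrt n\,\lambda_1(Z)\le K^{-1/4}\big)\le CK^{-1/4}.
\end{equation}

Next apply Proposition \ref{prop:deloc} to $\widehat M$ with $K_0=K$. After discarding an event of probability $CK^{-1/2}$, we fix a realization of $M$ in $\cN$ for which the rows of $\widehat M$ satisfy $\sum_ig_i^2\le K^2N$. Only the randomness of $I$ remains.

Suppose first that $u^\top\widehat M=0$ for some unit vector $u$. By \eqref{kernel}, $\sum_iu_i^4\le K^4/N$, so the support of $u$ has at least $N/K^4$ elements. The set $I$ meets this support with probability at least $1-e^{-K^4}$. When it does, the rows of $Z$ are linearly dependent. By \eqref{Zsmall}, these realizations of $M$ have total probability at most $CK^{-1/4}$.

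Suppose now that the $m=N-\nu$ rows of $\widehat M$ are linearly independent, and define the $c_i$ as in \eqref{proj} with $Y=\widehat M$. The $k$ largest eigenvalues of $R=N^{-2}\sum_ic_ic_i^\top$ are $x_l=(N\lambda_l(\widehat M))^{-2}$. With $\eta=K/N$,
\[
(\widehat M\widehat M^\top)^{-1}\le(1+K^2x_1)(\eta^2+\widehat M\widehat M^\top)^{-1}.
\]
Taking diagonal entries gives $|c_i|^2\le(1+K^2x_1)Ng_i/K$, and hence $\sum_i|c_i|^4\le(1+K^2x_1)^2N^3$.

Let $R_I=\frac m{nN^2}\sum_{i\in I}c_ic_i^\top$. The variance formula for sampling without replacement gives
\[
\E_I\|R_I-R\|_\HS^2\le\frac m{nN^4}\sum_i|c_i|^4\le\frac{(1+K^2x_1)^2}{K^8}.
\]
Thus $\|R_I-R\|\le(1+x_1)/K$ with probability at least $1-K^{-2}$. The kernel of $M^{(S)}$ now has dimension exactly $n'$. So by \eqref{proj}, the $k$ largest eigenvalues of $R_I$ are
\[
y_l=\frac mN\big(\sqrt n\,\lambda_l(Z)\big)^{-2}.
\]
Weyl's inequality gives $|x_l-y_l|\le(1+x_1)/K$. The case $l=1$ shows that $1+x_1\le2(1+y_1)$. Outside the event in \eqref{Zsmall} we have $y_1\le K^{1/2}$, and therefore $|\sqrt{x_l}-\sqrt{y_l}|\le2K^{-1/4}$ for all $l\le k$. The factor $m/N$ changes $\sqrt{y_l}$ by at most $CK^{1/4}/N$. Since $\Lambda$ is Lipschitz in the reciprocals of the singular values, the lemma follows.
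\end{proof}

\appendix

\section{Zero rows and columns}\label{app}

\begin{lem}\label{lem:zero}
Let $M$ be admissible, and let $\cN_S$ be the event that $M^{(S)}$ has no zero line. If $S_0\subset S$ and $|S|\le D$, then $\P(\cN_{S_0}\triangle\cN_S)\le\zeta+C/D$.
\end{lem}

\begin{proof}
On $\cN_S\setminus\cN_{S_0}$, some row in $S$ is zero. By \eqref{psi}, this has probability at most $De^{-\kappa D}\le C/D$. On $\cN_{S_0}\setminus\cN_S$, some nonzero column of $M$ vanishes outside $S$. By \eqref{psi}, this has probability at most
\[
\sum_{\text{columns }x}\Big(e^{-\psi_x(D^2)+D^3/(\kappa N)}-\P(M_x=0)\Big)\le\zeta+\frac{CzD^3}N\le\zeta+\frac CD . \qedhere
\]
\end{proof}

\begin{lem}\label{lem:harris}
Let $Z_1$ and $Z_2$ be the numbers of zero rows and zero columns of an $N\times N$ Bernoulli$(p)$ matrix. Each is binomial with parameters $N$ and $(1-p)^N$. For all integers $a,b$,
\[
0\le\P(Z_1\ge a,\ Z_2\ge b)-\P(Z_1\ge a)\,\P(Z_2\ge b)\le N^2p(1-p)^{2N-1}.
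\]
\end{lem}

\begin{proof}
The first assertion is clear. Both $\one_{\{Z_1\ge a\}}$ and $Z_1-\one_{\{Z_1\ge a\}}$ are nonincreasing functions of the entries, and likewise for $Z_2$. By Harris's inequality, the covariance of the two indicators lies between $0$ and $\operatorname{Cov}(Z_1,Z_2)=N^2p(1-p)^{2N-1}$.
\end{proof}

\end{document}
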